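\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}

\title{On the $\ell^2$-Betti numbers of $\Out(G)$ for hyperbolic groups $G$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a torsion-free hyperbolic group $G$, we determine all $\ell^2$-Betti numbers of $\Out(G)$. The answer is a finite sum over graphs in the $\ell^2$-Betti numbers of the one-ended free factors of $G$. We stratify the outer space of the Grushko decomposition and prove that the resulting spectral sequence degenerates. To evaluate its terms, we use acyclic subcomplexes of a marked graph complex, together with a Morse inequality that bounds $\ell^2$-Betti numbers by a Monge--Amp\`ere integral.
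\end{abstract}

\maketitle

\section{Introduction}

For a group $\Gamma$, let $P(\Gamma)=\sum_j b^{(2)}_j(\Gamma)t^j$ be the generating function of its $\ell^2$-Betti numbers. A torsion-free hyperbolic group $G$ has a Grushko decomposition
\[G=G_1*\cdots*G_k*F_r,\]
with each $G_i$ one-ended and $F_r$ free of rank $r$. In this paper we compute $P(\Out(G))$.

Let $\mathcal G_{k,r}$ be the finite set of isomorphism classes of connected graphs with first Betti number $r$ and $k$ labelled vertices, in which every unlabelled vertex has valence at least $3$. Write $s_i$ for the valence of the $i$th labelled vertex. A set of edges is an \emph{admissible forest} if it contains no cycle and no path between distinct labelled vertices. Let $N$ be the number of permutations of the $G_i$ that preserve their isomorphism types.

\begin{mainthm}\label{A}
If $k\ge1$, then
\[P(\Out(G))=\frac{t^{2k+2r-2}}{N}\prod_{i=1}^kP(\Out(G_i))
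\sum_{C\in\mathcal G_{k,r}}\ \sum_{\substack{F\subset C\\ \mathrm{admissible}}}
\frac{(-1)^{|F|}}{|\Aut(C)|}\prod_{i=1}^k\Bigl(-\frac{P(G_i)}{t}\Bigr)^{s_i}.\]
If $H$ is one of the $G_i$ or a nonabelian free group of finite rank, then
$P(\Out(H))=|\chi(\Out(H))|\,t^a$, where:
\begin{enumerate}
\item $a=2r-3$ if $H=F_r$;
\item $a=\lfloor n/2\rfloor$ if $\Out(H)$ is commensurable with the mapping class group of a surface, orientable or not, whose Teichm\"uller space has real dimension $n$;
\item in all other cases $\Out(H)$ is finite, so $a=0$, or $P(\Out(H))=0$.
\end{enumerate}
\end{mainthm}

For example, put $p_i=P(G_i)$. Up to the factor $N^{-1}\prod P(\Out(G_i))$, the theorem gives
\[p_1p_2p_3(2t+p_1+p_2+p_3)\ \text{ for }G_1*G_2*G_3,\qquad
\tfrac18p_1^4+\tfrac13tp_1^3+\tfrac14t^2p_1^2\ \text{ for }G_1*F_2.\]
Thus the $\ell^2$-homology is in general spread over many degrees, and the Euler characteristic does not determine it. After terms are collected, the graph sum has nonnegative coefficients. It follows that, for $k\ge1$ and $k+r\ge2$, the group $\Out(G)$ is $\ell^2$-acyclic exactly when some $G_i$ or some $\Out(G_i)$ is.

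The graph sum comes from a filtration of the outer space of $G$. Its differentials are induced by diagonal maps $G_i^s\to G_i^{s'}$, and we use hyperbolicity to show that they all vanish (Proposition~\ref{strata}). No residual finiteness of $G$ is assumed. To evaluate the terms we need the cases of free groups and of nonorientable surfaces. We know of no published proof of either, so we give proofs in Sections~\ref{sec:free} and~\ref{sec:surf}. The second rests on a general Morse inequality, Proposition~\ref{morse}, which may be useful elsewhere. We do not treat hyperbolic groups with torsion.

\subsection{Related work on $\ell^2$-Betti numbers}
For orientable surfaces, part (2) follows from work of Gromov and McMullen \cite{Gr,Mc}; see \cite[Appendix D]{Ki}. Gaboriau--No\^us \cite{GN} show that $b^{(2)}_{2r-3}(\Out(F_r))>0$, and part (1) is their Question 1.2. Vanishing in a range of degrees for free Coxeter groups is proved in \cite{GGH}, and the first $\ell^2$-Betti number for right-angled Artin groups is treated in \cite{Es}. McCammond--Meier \cite{MM} compute the $\ell^2$-Betti numbers of pure symmetric automorphism groups of free groups. The relevant Euler characteristics are computed in \cite{HZ,GHJ} for surfaces, in \cite{SV,BV} for free groups, and in \cite{JMM} for free products with $r=0$.

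\subsection{Relation to earlier methods}
Killing cup products with bounded primitives is an idea of Gromov \cite{Gr}. Lemma~\ref{graphs} is a version for marked graphs of a degree bound of Willwacher \cite{Wi}, and uses his device of an external vertex. Proposition~\ref{morse} combines the Morse inequalities of Witten and Demailly \cite{Wt,De}, and its proof follows Berman's rescaling method \cite{Be}. Bismut--Ma--Zhang \cite{BMZ} prove the vanishing of the twisted cohomology when there are no critical points.

\section{Twisted coefficients and extensions}

In this section we fix conventions and record two approximation lemmas. For a $\Gamma$-CW pair, $H^\Gamma_*$ denotes the homology of the Borel construction with coefficients in the von Neumann algebra of $\Gamma$, and $P$ records its dimensions. We work modulo modules of dimension zero. Inequalities between polynomials are coefficientwise. A group \emph{vanishes below $a$} if $t^a$ divides $P$, and is \emph{acyclic} if $P=0$.

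We use the following facts from \cite{Lu}. The polynomial $P$ is invariant under induction, is multiplicative in products, and is multiplied by the index on passing to a subgroup of finite index. Infinite abelian groups are acyclic. So are groups $H\rtimes\ZZ$ with $H$ of finite type, and groups with an acyclic normal subgroup. We also use L\"uck's approximation theorem.

The next lemma and its proof are a special case of the work of Boschheidgen--Jaikin-Zapirain \cite{BJ}.

\begin{lemma}\label{twist}
Let $\Gamma$ be residually finite, let $(X,Y)$ be a free $\Gamma$-CW pair of finite type, and let $W$ be a representation preserving a lattice. Along the net of normal subgroups $\Gamma'$ of finite index,
\[\frac{\dim H^j(X/\Gamma',Y/\Gamma';W)}{[\Gamma:\Gamma']}\longrightarrow \dim W\cdot b_j^{(2)}(X,Y).\]
\end{lemma}

\begin{proof}
Let $p$ be prime, and suppose $\Gamma'$ acts trivially on the lattice modulo $p$. Then the twisted and untwisted cochain complexes agree modulo $p$. If the rank of a differential drops by $u$ modulo $p$, then $p^u$ divides a nonzero minor. Hadamard's inequality gives $u\le C[\Gamma:\Gamma']/\log p$, with $C$ independent of $p$ and $\Gamma'$. Apply L\"uck approximation and let $p\to\infty$.
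\end{proof}

\begin{lemma}\label{ext}
Let $1\to A\to\Gamma\to Q\to1$ be an extension of residually finite groups of finite type. Then $P(\Gamma)\le P(A)P(Q)$, with equality if $P(A)$ is a monomial.
\end{lemma}

\begin{proof}
Choose a residual chain $\Gamma_i$ and put $A_i=A\cap\Gamma_i$. Intersecting $\Gamma_i$ with the preimage of a normal subgroup of finite index in $Q$ does not change $A_i$. By Lemma~\ref{twist} we can therefore arrange that the Hochschild--Serre spectral sequence of $\Gamma_i$ satisfies
\[\dim E_2^{pq}/[\Gamma:\Gamma_i]\longrightarrow b^{(2)}_p(Q)\,b_q^{(2)}(A).\]
This gives the inequality. If only one row survives in the limit, the differentials have negligible rank.
\end{proof}

\section{A stratification of outer space}

In this section $G=G_1*\cdots*G_k*F_r$, with $k\ge1$ and $k+r\ge2$. The $G_i$ are nontrivial torsion-free hyperbolic groups, not necessarily one-ended. Fix subgroups $O_i\le\Out(G_i)$ of finite type, with preimages $\widetilde O_i\le\Aut(G_i)$. Let $O\le\Out(G)$ consist of the classes that preserve the conjugacy class of each $G_i$ and induce an element of $O_i$ on it. Put
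\[\Lambda_i(s)=G_i^{s-1}\rtimes\widetilde O_i,\qquad \Gamma_{g,s}=F_g^{s-1}\rtimes\Aut(F_g).\]
The outer automorphisms that preserve a free splitting and act trivially on its graph form the direct product, over the vertices $v$, of the groups $G_v^{s_v-1}\rtimes\Aut(G_v)$, where $s_v$ is the valence \cite[\S4]{Le}.

\subsection{The terms of the sum}
A \emph{marked graph} of type $(g,s)$ is a connected graph of genus $g$ with $s$ labelled legs and all valences at least $3$, together with a class of homotopy equivalences, relative to the legs, from a fixed graph.

Let $D_{g,s}$ be the chain complex spanned by marked graphs with an oriented forest, graded by the size of the forest. The forest may contain legs, but at most one in each component. The differential is the signed sum of all ways to remove an element from the forest, or to contract an element that is not a leg. The group $\Gamma_{g,s}$ acts on the basis with finite stabilizers and finitely many orbits. Note that $D_{g,s}$ is zero above degree $2g-2+s$. Also $D_{g,1}$ is acyclic, by adding the leg to the forest or removing it.

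A \emph{type} $\tau$ is a connected graph with $k$ labelled vertices, of valences $s_i$, and some unlabelled vertices $c$, of genus $g_c$ and valence $s_c$. We require that $2g_c-2+s_c>0$, that every edge meet a labelled vertex, and that $b_1(\tau)+\sum g_c=r$. Then
\begin{equation}\label{degree}
\sum_c(2g_c-2+s_c)=2k+2r-2-\sum_is_i.
\end{equation}

\begin{prop}\label{strata}
We have
\[P(O)\le\sum_\tau\frac1{|\Aut(\tau)|}\prod_cP(D_{g_c,s_c})\prod_iP(\Lambda_i(s_i)).\]
Equality holds if each $i$ satisfies one of the following conditions:
\begin{enumerate}
\item[(a)] $G_i$ is not cyclic and $O_i=1$;
\item[(b)] there is an $a$ such that $P(\Lambda_i(s))$ is a scalar multiple of $t^{a+s}$ for all $s\ge1$.
\end{enumerate}
\end{prop}

\subsection{Diagonals}
Let $E$ be the functorial simplicial model of $EG_i$. Let $\Delta\subset E^s$ be the locus where two coordinates lie in the same $G_i$-orbit. The group $\Lambda_i(s)$ acts on $(E^s,\Delta)$.

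\begin{lemma}\label{diag}
Under (a) or (b), the map $H_*^{\Lambda_i(s)}(E^s)\to H_*^{\Lambda_i(s)}(E^s,\Delta)$ is injective.
\end{lemma}

\begin{proof}
Assume (b). The space $\Delta$ is a homotopy colimit over the partitions of the $s$ coordinates into fewer than $s$ blocks. A chain whose coarsest partition has $j$ blocks has dimension at most $s-1-j$, and carries homology in degree $a+j$. So $\Delta$ has no homology in degree $a+s$, which is the only degree in which $E^s$ has any.

Assume (a), so that $\Lambda_i(s)=G_i^s$. Replace $E$ by a simplicial model of finite type. We prove the dual statement in reduced $\ell^2$-cohomology, by induction on $s$. The pair $(E^s,\Delta)$ is obtained from $(E^{s-1},\Delta)\times E$ by adding to the subspace the graphs of the maps $\phi(x)=gx_j$, for $j<s$ and $g\in G_i$. These graphs are disjoint outside $\Delta\times E$. It is therefore enough to show that restriction to each graph is zero. By the K\"unneth formula, we must show that $\gamma\smile\phi^*\alpha$ is a limit of $\ell^2$-coboundaries, for $\ell^2$-cocycles $\gamma$ on $(E^{s-1},\Delta)$ and $\alpha$ on $E$.

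If $\deg\alpha=0$, then $\alpha=0$. If $\deg\alpha\ge2$, then $\alpha=du$ with $u$ bounded, since the $\ell^\infty$-cohomology of a hyperbolic group vanishes in degrees at least $2$ \cite{Mi}. Then $\pm\gamma\smile\phi^*u$ is an $\ell^2$-primitive. If $\deg\alpha=1$, write $\alpha=du$, where we may assume $u$ is real, and truncate $u$ at $\pm R$. The coboundaries $\gamma\smile\phi^*du_R$ tend to $\gamma\smile\phi^*\alpha$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{strata}]
Consider the free splittings $T$ of $G$ whose nontrivial vertex groups are the conjugates of the $G_i$. The spine of this outer space is contractible \cite{GL}. It has one cube for each $T$ together with an admissible forest in $T/G$.

Let $E(T)\cong\prod(EG_i)^{s_i}$ be the space of equivariant choices of a point of $EG_v$ for each edge at each vertex $v$ with $G_v\ne1$. A collapse $T\to T'$ induces a map $E(T)\to E(T')$: an edge of $T'$ at $v$ receives the point of the first edge on the path to it from $v$ in $T$. If no edge at a labelled vertex is collapsed, this map is an isomorphism. Otherwise the total valence $\nu(T)=\sum s_i$ increases, and the image lies in the locus $\Delta(T)$ where some factor lies in $\Delta$.

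Multiplying each cube by $E(T)$ and gluing gives a contractible $O$-complex $\cE$. Filter it by the subcomplexes $\cE_{\ge\nu}$ on which $\nu(T)\ge\nu$. In $(\cE_{\ge\nu},\cE_{>\nu})$, group the cells according to the splitting obtained by collapsing all edges that meet no labelled vertex. The orbits of these splittings are the types $\tau$. The stabilizer of one contains $\prod\Gamma_{g_c,s_c}\times\prod\Lambda_i(s_i)$ with index $|\Aut(\tau)|$, and the corresponding chain complex is $\bigotimes D_{g_c,s_c}\otimes C_*(E(T))$. This proves the inequality.

Now let $\cE'$ be the complement of the open cells that have $\nu(T)=\nu$ and lie outside $\Delta(T)$. It is a subcomplex, because cells of smaller valence are attached along $\Delta(T)$. By Lemma~\ref{diag} and the K\"unneth formula, the composite
\[H^O_*(\cE_{\ge\nu},\cE_{>\nu})\to H^O_*(\cE,\cE_{>\nu})\to H^O_*(\cE,\cE')\]
is injective. So the first map is injective for every $\nu$, and equality follows.
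\end{proof}

\section{Acyclic subcomplexes and the homology of $D_{g,s}$}\label{sec:free}

In this section we show that $D_{g,s}$ has $\ell^2$-homology only in its top degree. Let $K_{g,s}$ be the rational chain complex spanned by marked graphs of type $(g,s)$, graded by the number of edges. Its differential is the signed sum of contractions of edges that are not loops.

\begin{lemma}\label{graphs}
The ordinary homology of $K_{g,s}$ vanishes below degree $2g-3+s$, and below degree $2g-2+s$ if $g\ge1$.
\end{lemma}

\begin{proof}
Filter $K_{g,s+1}$ by the number of edges left after forgetting the last leg. The graded pieces record the position of that leg in the universal cover of a marked graph, with vertices in degree $0$ and edges and legs in degree $1$. They have homology only in degree $1$ if $s\ge1$. If $s=0$, they show that $K_{g,1}\simeq K_{g,0}$. The cases $(0,3)$ and $(1,1)$ are clear, so it remains to treat $(g,1)$ for $g\ge2$. We use induction on $g$.

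For $s\ge1$ and $(g,s)\ne(1,1)$, the subcomplex of graphs with a loop is acyclic. We use a filtration of the kind in \cite{CGV} and \cite[\S5]{BCK}. Call an edge a \emph{stem} if it is a bridge to a trivalent vertex carrying a loop, and filter by the number of edges that are not stems. Each loop can independently be placed on a stem or not, so the graded pieces are tensor powers of $\mathbb Q\xrightarrow{\sim}\mathbb Q$. We may therefore set graphs with loops equal to zero.

Let $B_g$ be the analogous complex of loopless marked graphs with a base vertex of any positive valence. It is acyclic, since contracting the edge at a univalent base vertex is a bijection onto the remaining graphs. Let $I_g$ be its quotient spanned by the graphs that stay connected when the base vertex is deleted. Filter $B_g$ by the number of components after this deletion. The graded pieces other than $I_g$ are sums of tensor products of complexes $I_{g'}$ with $1\le g'<g$. Hence $I_g$ is acyclic, by induction.

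Finally, filter $I_g$ by the valence $j$ of the base vertex. The $j$th piece is induced from $K_{g-j+1,j}$, shifted by $j$. For $j\ge2$ its homology vanishes below degree $2(g-j+1)-3+2j=2g-1$. The quotient $j=1$ therefore has no homology below degree $2g$, and $K_{g,1}$ has none below degree $2g-1$.
\end{proof}

Write $\Phi(G_1,\dots,G_k;r)$ for the group $O$ with all $O_i=1$. Write $\Phi_{k,r}$ for this group when every $G_i$ is $F_2$, and put $\Phi_{0,r}=\Out(F_r)$. When the $G_i$ are free, these groups are residually finite and of finite type \cite{GL}. Put $d(k,r)=2k+2r-2$ for $k\ge1$, and $d(0,r)=2r-3$.

\begin{prop}\label{free}
The group $\Phi_{k,r}$ vanishes below $d(k,r)$, and $P(D_{r,s})$ is a scalar multiple of $t^{2r-2+s}$.
\end{prop}

\begin{proof}
We use induction on $r$. For $k=1$, a type with nonzero contribution has all $s_c\ge2$, hence all $g_c<r$. By Proposition~\ref{strata} and \eqref{degree}, for a free group $B\neq 1$ of finite rank,
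\begin{equation}\label{one}
\Phi(B;r)\text{ vanishes below }2r,\text{ or below }2r-1\text{ if }B\cong\ZZ.
\end{equation}

We next treat $k=0$ with $r\geq 2$, and then $k=2,3,\dots$ in turn. Put $\Phi=\Phi_{k,r}$. Let $\cS$ be the complex of all free splittings in which the $G_i$ are elliptic. It is contractible \cite{Ha}, \cite[\S5]{BG}. Call a vertex of a splitting \emph{special} if its group is nontrivial. Filter $\cS$ lexicographically by the first Betti number of the graph, the number of special vertices, and minus their total valence.

A graded piece is indexed by the splitting $\overline T$ obtained by collapsing all edges that meet no special vertex. Its chain complex is $\bigotimes_cK_{g_c,s_c}$, shifted by one less than the number of edges of $\overline T$. At a special vertex $v$, the factor of the stabilizer vanishes below $d(k_v,r_v)+s_v$. This follows from induction and Lemma~\ref{ext}, or directly if the vertex group is cyclic. Adding these bounds to those of Lemma~\ref{graphs}, we find that the piece vanishes below
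\[2k+2r-4+b_1(\overline T)+\#\{c:g_c\ge1\}+\#\{v:k_v\ge1\}.\]
This is at least $d(k,r)$, except on the subcomplex $\cS'$ of splittings whose graph is a tree and which have all the $G_i$ at one vertex. So $H_j^\Phi(\cS')\to H_j^\Phi(\mathrm{pt})$ is surjective for $j<d(k,r)$.

Let $\mathcal F$ be the poset of conjugacy classes of nontrivial proper free factors that contain a conjugate of each $G_i$. This surjection factors through $H^\Phi_j(\mathcal F)$. For $k\ge2$, send a splitting to the vertex group containing the $G_i$. For $k=0$, the complex of pairs $(T,v)$, with $T\in\cS'$ and $v$ special, maps to $\mathcal F$ in the same way. Its projection to $\cS'$ is split on chains by $T\mapsto\sum_v(r_v/r)(T,v)$, which is a chain map because ranks add under contraction.

The stabilizer of a flag $B_1<\dots<B_p$ in $\mathcal F$ is an iterated extension of $\Phi_{k,r_0}$ and the groups $\Phi(B_j;r_j)$, where $r_0<r$ and $\sum_{j\ge0}r_j=r$. By \eqref{one} and Lemma~\ref{ext}, it vanishes below $d(k,r)$. If $B_1\cong\ZZ$, the loss of one in \eqref{one} is compensated because $d(0,1)=-1$. Hence $H_j^\Phi(\mathcal F)=0$ for $j<d(k,r)$, which proves the first claim.

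For $s\ge2$, the star-shaped type gives $t^sP(D_{r,s})\le P(\Phi_{s,r})$, by the equality case of Proposition~\ref{strata}. This proves the second claim.
\end{proof}

\section{A Morse inequality}

In this section we prove the analytic estimate needed for surfaces. Let $\Gamma$ be residually finite and act freely, properly and cocompactly on an $n$-manifold with corners $\widetilde K$. Suppose the boundary of $K=\widetilde K/\Gamma$ consists of two transverse faces $\partial_1,\partial_2$, with outward collar coordinates $\rho_1,\rho_2$. Let $V$ be a complex representation of dimension $q+1$ that is defined over $\ZZ$, and put $Z=(\widetilde K\times\PP V)/\Gamma$.

A \emph{weight} is a smooth invariant function $F$ on $\widetilde K\times(V\smallsetminus0)$ such that $F(x,\lambda v)=F(x,v)+\log|\lambda|^2$. The $2$-form $\Omega=d\,\partial_vF$ descends to $Z$. Let $\cC\subset Z$ be the zero set of $d_xF$. We call $F$ \emph{generic} if $d_xF$ vanishes transversely, so that $\dim\cC=2q$, and the Hessian of $F$ in $x$ is nondegenerate almost everywhere on $\cC$.

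\begin{prop}\label{morse}
Let $F$ be generic, with $\partial F/\partial\rho_1>0$ on $\partial_1$ and $\partial F/\partial\rho_2<0$ on $\partial_2$. Then
\[\sum_jb_j^{(2)}(K,\partial_2)\le C_{n,q}\int_{\cC}|\Omega^q|,\]
where $C_{n,q}$ depends only on $n$ and $q$.
\end{prop}

\begin{proof}
Attach infinite collars to $K$. Without changing $\cC$, modify $F$ near the boundary and extend it so that $F-\rho_1$ is independent of $\rho_1$ for large $\rho_1$, and $F+\rho_2$ is independent of $\rho_2$ for large $\rho_2$. Choose a metric on the base and Hermitian metrics on the fibers, all constant along the ends.

On a finite cover $Z'$, consider the complex of forms $\Lambda^*T^*K\otimes\Lambda^{0,*}\PP V\otimes\mathcal O(m)$, with differential $d_x+\bar\partial$ and metric $e^{-mF}$ on $\mathcal O(m)$. Let $\mathcal H$ be its space of $L^2$ harmonic forms.

A class in $H^*(K',\partial_2;\operatorname{Sym}^mV^*)$ has a representative that vanishes on the second end and is constant along the first. This representative is in $L^2$. By Lefschetz and Serre duality, a nonzero class pairs nontrivially with a closed form that has the opposite behavior on the ends. That form is in $L^2$ for the dual metric. Hence harmonic projection is injective on classes. By Lemma~\ref{twist}, it suffices to bound
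\[\limsup_{m\to\infty}\ \sup_{Z'}\ \frac{\dim\mathcal H}{m^q\deg(Z'/Z)}.\]

In a unitary frame, the sum of the differential and its adjoint is $D+\frac m2\hat c(d_xF)$. Here $D$ is a Dirac-type operator coupled to a unitary connection, and $\hat c$ is exterior plus interior multiplication. The operator $\hat c(d_xF)$ anticommutes with the symbol of $D$, so its anticommutator with $D$ is bounded independently of $m$. Squaring gives
\[m\int|d_xF|^2|\alpha|^2\le C\int|\alpha|^2\qquad(\alpha\in\mathcal H).\]
By transversality, half of the mass of each $\alpha$ lies in the tube of radius $Rm^{-1/2}$ around $\cC$, for some $R$ independent of $m$ and $Z'$.

Let $S_m(z)$ be the supremum of $|\alpha|^2$ at points over $z$, for unit $\alpha\in\mathcal H$ on any finite cover. For an orthonormal basis of $\mathcal H$ we have $\sum|\alpha_i|^2\le2^{n+q}S_m$. So $\dim\mathcal H/\deg(Z'/Z)$ is at most $2^{n+q+1}$ times the integral of $S_m$ over the tube.

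Rescale by $\sqrt m$ at a point $z_0\in\cC$. After a holomorphic change of frame, $mF$ converges smoothly to its quadratic part $F_0$ on $\mathbb R^n\times\mathbb C^q$. Interior elliptic estimates show that $m^{-n/2-q}S_m$ is uniformly bounded on the tube. They also show that rescaled unit harmonic forms subconverge to harmonic forms for $F_0$ of norm at most $1$. So the upper limit of the rescaled function is at most the Bergman function $B_0=\sum|\beta_i|^2$ of the model, where the $\beta_i$ are an orthonormal basis of its harmonic forms. By Fatou's lemma, it remains to compute the integral of $B_0$ over the normal space to $T=T_{z_0}\cC$, for almost all $z_0$.

Translation along $T$ changes $F_0$ by a pluriharmonic function on $\mathbb C^q$, so $T$ acts projectively and unitarily on the model. The integral in question is the von Neumann dimension of its reduced $L^2$-cohomology, per unit volume of $T$. Changing the constant metric on forms does not change this dimension, viewed as a density on $T$.

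Suppose the Hessian in $x$ is nondegenerate. Then $T$ is the graph of a real linear map $x=x(\xi)$. The substitution $x'=x-x(\xi)$ induces an automorphism of the complex, which is the de Rham complex modulo the forms $d\xi_i$. It gives $F_0=Q(x')+Q'(\xi)$. The model is then the tensor product of the Witten complex of $Q$, whose cohomology is one-dimensional, and the Dolbeault complex of $Q'$. The latter has density $|(\partial\bar\partial Q')^q|/((2\pi)^qq!)$ by \cite[Theorem 1.1]{Be}. Finally, $\bar\partial\partial Q'=\Omega|_T$.
\end{proof}

\section{Nonorientable surfaces}\label{sec:surf}

In this section we supply the surface terms in Theorem~\ref{A}.

\begin{prop}\label{surf}
Let $S$ be a nonorientable surface with punctures and $\chi(S)<0$, and let $n$ be the dimension of its Teichm\"uller space. If $n$ is even, then $\Mod(S)$ is acyclic. If $n$ is odd, then $P(\Mod(S))$ is a scalar multiple of $t^{(n-1)/2}$.
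\end{prop}

The parity of $n$ is that of the number $c$ of crosscaps. By the Birman sequence and Lemma~\ref{ext}, for each $c$ it suffices to treat one number of punctures. Until Section~\ref{sec:odd}, let $S$ be closed, with $c\ge4$ even.

\subsection{The Hodge norm near the boundary}
Let $X\to S$ be the orientation double cover, with deck involution $\sigma$. Let $\Gamma\le\Mod(S)$ be the subgroup acting trivially on $H_1(X;\ZZ/3)$, and let $M$ be the quotient of Teichm\"uller space by $\Gamma$. Put $V=H^1(S;\mathbb C)=H^1(X;\mathbb C)^\sigma$. Let $f(x,v)=\log\|v\|_x^2$, using the Hodge norm.

For a simple curve $\gamma$ with lift $\tilde\gamma$, put $\alpha_\gamma(v)=v(\tilde\gamma)$. Let $\gamma^\vee\in V$ be the invariant part of the Poincar\'e dual of $\tilde\gamma$. Both vanish exactly when $\tilde\gamma$ is null-homologous. If $\gamma$ is two-sided and nonseparating, then $\gamma^\vee\ne0$. If $\gamma$ is one-sided, then $\gamma^\vee=0$ and $\alpha_\gamma\ne0$, because $w_1$ vanishes on the torsion of $H_1(S;\ZZ)$ when $c$ is even. Call $\gamma$ \emph{null} if $\alpha_\gamma=0$. Null curves are thus two-sided.

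The space $M$ is covered by finitely many plumbing charts around stable real curves \cite{Se}. A chart is associated with a multicurve on $S$. It has bounded analytic coordinates, and a parameter $t_\gamma=e^{-\ell_\gamma+i\vartheta_\gamma}$ for each curve of the multicurve. The angle $\vartheta_\gamma$ is bounded, and is zero if $\gamma$ is one-sided. We measure $d_xf$ in these coordinates, using $\ell_\gamma$ and $\vartheta_\gamma$.

By \cite[Chapter III]{Fa}, the period matrix of $X$ is
\[R+iY=\frac1{2\pi i}\sum_e(\log t_e)\,u_eu_e^T+\text{holomorphic}.\]
Here $e$ runs over the nodes of $X$, the $u_e$ are the vanishing cycles, and conjugate nodes have conjugate parameters. In a small chart, $R$ is bounded and $Y$ is comparable to $I+\sum\ell_eu_eu_e^T$. A class with periods $(a,b)$ has squared norm $|a|_Y^2+|b-Ra|^2_{Y^{-1}}$. Differentiating at a unit vector $v$ gives, with constants $\kappa>0$ and $\kappa'\ne0$,
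\begin{align}
\partial f/\partial\ell_\gamma&=\kappa\bigl(|\alpha_\gamma(v)|^2-|\langle\gamma^\vee,v\rangle|^2\bigr)+O(|t_\gamma|)=O(1/\ell_\gamma),\label{rad}\\
\partial f/\partial\vartheta_\gamma&=\kappa'\re\bigl(\alpha_\gamma(v)\langle\gamma^\vee,v\rangle\bigr)+O(|t_\gamma|).\label{ang}
\end{align}

\begin{lemma}\label{loj}
The form $d_xf$ is nowhere zero. For each chart there are $\epsilon>0$ and finitely many nonseparating curves $\gamma$ such that, for all unit $v$,
\[\min_\gamma\bigl(|\alpha_\gamma(v)|+|\langle\gamma^\vee,v\rangle|\bigr)\le C|d_xf|^\epsilon.\]
\end{lemma}

\begin{proof}
Write $v=\omega+\sigma^*\omega$ with $\omega$ holomorphic. By Rauch's formula, $d_xf$ is a nonzero constant times the real quadratic differential $\varphi=\omega\cdot\overline{\sigma^*\omega}$. So it is nonzero. The identification of the logarithmic cotangent bundle with quadratic differentials extends over the boundary, so $|d_xf|\asymp|\varphi|$. Moreover, $\omega$ stays in a compact part of the extended Hodge bundle.

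Take the nonseparating curves of the multicurve, together with a one-sided curve in each nonorientable complementary piece. The periods of $\omega$ on their lifts are analytic on the closed chart, and they bound the two terms in the statement. By the \L ojasiewicz inequality, it suffices to show that $\varphi=0$ forces $\omega$ to have zero period on all lifts of one of these curves.

If $\varphi=0$, then $\omega$ vanishes on a component of the preimage of each piece. If some piece is nonorientable, its preimage is connected and we are done. Otherwise, choosing such components orients all the pieces. The curves across which this orientation does not extend are dual to $w_1\ne0$, so one of them is nonseparating. Each of its lifts borders a component on which $\omega=0$.
\end{proof}

\subsection{The weight}
Below, \emph{definable} refers to the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$ \cite{DM}. Use a smooth definable partition of unity on the compactification to construct functions $\rho_1,\rho_2$ on $M$ as follows. In each chart, $\rho_2$ is $\sum\ell_\gamma$ over the null curves and $\rho_1$ is $\sum\ell_\gamma$ over the other curves, up to functions that are smooth on the closed chart. For large $L$, the set $K=\{\rho_1,\rho_2\le L\}$ is a compact manifold with corners.

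Let $M_0\subset M$ be the locus where some null curve has hyperbolic length below a fixed small constant. Its preimage in Teichm\"uller space is equivariantly homotopy equivalent to the complex of null multicurves. Every stabilizer there has an infinite normal subgroup of Dehn twists, so $M_0$ has no $\ell^2$-homology. For large $L$, we have $\partial_2\subset M_0$, and $K$ contains the thick part of $M$, which is homotopy equivalent to $M$ \cite[\S5]{Pi}. The isomorphism from the $\ell^2$-homology of $M$ to that of $(M,M_0)$ thus factors through $(K,\partial_2)$, and
\begin{equation}\label{compare}
P(\Gamma)\le P(K,\partial_2).
\end{equation}

Put $h(\rho)=\delta^{1/2}e^{(\rho-L)/\delta}$ and
\[F=f+h(\rho_1)-h(\rho_2)+p.\]
Here $p$ is a polynomial of degree at most $2$ in a fixed definable immersion of $M$ into Euclidean space. Given $L$, we choose $\delta$ small, and then $p$ small and general. Such polynomials span all $2$-jets, so $F$ satisfies the hypotheses of Proposition~\ref{morse}. All constants below are independent of $L$, $\delta$ and $p$.

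On $\cC$ we have $d_xf=-\lambda_1d\rho_1+\lambda_2d\rho_2+O(e^{-2L})$, where $\lambda_j>0$, and $\lambda_j\le e^{-2L}$ unless $\rho_j\ge L-1$. In the latter case some $\ell_\gamma$ occurring in $\rho_j$ is at least $L/C$. So \eqref{rad} gives $\lambda_j=O(1/L)$, and hence
\begin{equation}\label{small}
|d_xf|=O(1/L)\quad\text{on }\cC.
\end{equation}
Comparing signs in \eqref{rad}, and using \eqref{ang}, we also find that on $\cC$, for unit $v$ and each curve of the chart,
\begin{equation}\label{three}
\begin{aligned}
|\alpha_\gamma(v)|^2&=O(|t_\gamma|)&&\text{if }\gamma^\vee=0,\\
|\langle\gamma^\vee,v\rangle|^2&=O(|t_\gamma|)&&\text{if }\alpha_\gamma=0,\\
\re\bigl(\alpha_\gamma(v)\langle\gamma^\vee,v\rangle\bigr)&=O(|t_\gamma|)&&\text{in all cases.}
\end{aligned}
\end{equation}

\begin{lemma}\label{mass}
We have $\int_\cC|\Omega^q|\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Cover $K$ by $O((\log L)^n)$ boxes, each lying in a chart, on which every $\ell_\gamma$ varies by a factor of at most $2$. We show that each box has mass $O(L^{-\epsilon'})$ for a fixed $\epsilon'>0$. Fix a point $x_0$ of a box, and use its Hodge norm on $V$. All Hodge norms in the box are uniformly comparable to it.

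Put $\eta=\langle\,\cdot\,,v\rangle_x$. The map $(x,v)\mapsto([v],[\eta])$ sends the box into a fixed compact subset of $\{\eta(v)\ne0\}\subset\PP V\times\PP V^*$. The form $\Omega$ is the pullback of the holomorphic symplectic form $d(\eta(dv)/\eta(v))$. Since $dF=2\re\partial_vF$ on $\cC$, the form $\re\Omega$ vanishes on $\cC$.

We will use the following estimate. Let $H$ be a real function in a fixed definable family, and let $\beta$ be a bounded $(2q-1)$-form on the target. On the part of $\cC$ over the box where $|H|\le u$,
\begin{equation}\label{area}
\int|dH\wedge\beta|\le Cu.
\end{equation}
Indeed, expand $\beta$ in bounded semialgebraic coordinates $y_i$, and apply the area formula to the maps $(H,y_{i_1},\dots,y_{i_{2q-1}})$. By o-minimality, the number of isolated points in a fiber is bounded independently of all parameters. In particular, the part where $[v]$ or $[\eta]$ lies within $u$ of a given complex hyperplane has mass $O(u)$. This holds because $\Omega^q$ is divisible by the differential of an affine equation of the hyperplane.

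Suppose first that $\ell_\gamma(x_0)\le L^\epsilon$ whenever $\tilde\gamma$ is homologically nontrivial. Then $Y=O(L^\epsilon)$, so each nonzero $\alpha_\gamma$ or $\gamma^\vee$ in Lemma~\ref{loj} has norm at least $L^{-\epsilon/2}/C$. By that lemma and \eqref{small}, either $[v]$ or $[\eta]$ lies within $O(L^{-\epsilon/2})$ of one of finitely many hyperplanes, and we are done.

Otherwise, some such $\gamma$ has $\ell_\gamma(x_0)>L^\epsilon$. Then $|t_\gamma|$ is smaller than every power of $1/L$. If $\gamma^\vee=0$ or $\alpha_\gamma=0$, then \eqref{three} again gives a hyperplane. So assume both are nonzero.

By the pigeonhole principle, there is an $\epsilon_1\in\{\epsilon,\epsilon/8,\dots,\epsilon/8^n\}$ such that, with $U=L^{\epsilon_1/8}$, no $\ell_\beta(x_0)$ lies in $(U,U^8]$. Call $\beta$ \emph{deep} if $\ell_\beta(x_0)>U^8$. Thus $\gamma$ is deep. Let $\Pi_x$ be the orthogonal projection onto the span of the $\beta^\vee$ with $\beta$ deep, and put $\Pi=\Pi_{x_0}$. We claim that, on the box,
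\begin{equation}\label{proj}
\|\Pi_x-\Pi\|=O(U^{-2}).
\end{equation}

It suffices to prove the analogous statement in $H^1(X)$, for the subspace of periods $(0,w)$ with $w$ in the span $W$ of the deep $u_e$. Write $Y=Y'+Y''$, where $Y'$ is the sum of the deep logarithmic terms, so that $Y''=O(U)$. Let $w\in W$ have $|w|_{Y^{-1}}=1$, and put $y=Y^{-1}w$. Since $|y|_Y=1$, the Euclidean component $y_1$ of $y$ in $W$ is $O(U^{-4})$. Its component $y_2$ in $W^\perp$ satisfies $y_2^TYy_2=-y_2^TY''y_1$, so $|y|=O(U^{-3})$.

Now let $(a,b)$ be a unit class orthogonal to the subspace at $x_0$. Then $b-R(x_0)a=Y''(x_0)z$ with $z\in W^\perp$ bounded, so $|b-Ra|=O(U)$. Its inner product with $(0,w)$ at $x$ is $(b-Ra)^Ty=O(U^{-2})$. This proves \eqref{proj}.

For $A\in\operatorname{End}V$, put $h_A=\eta(Av)/\eta(v)$. These are moment maps, so the Poisson bracket of $\re\Omega$ satisfies $\{\re h_A,\re h_B\}=\pm\re h_{[A,B]}$. Let $A$ be the map $v\mapsto\alpha_\gamma(v)\gamma^\vee$, scaled to norm one. Then $\Pi A=A$ and $A\Pi=0$. So the functions $H_1=\re h_A$ and $H_2=\re h_{i\Pi}$ have bracket $\pm\operatorname{Im}h_A$. Both are $O(U^{-2})$ on $\cC$, by \eqref{three} and \eqref{proj}, since $\Pi_x$ is self-adjoint at $x$.

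On a Lagrangian plane we have $|\{H_1,H_2\}|\le C(|dH_1|+|dH_2|)$, where the differentials are restricted to the plane. Hence \eqref{area} gives
\[\int|\operatorname{Im}h_A|\,|\Omega^q|=O(U^{-2}).\]
Outside a set of mass $O(U^{-1})$ we therefore have $|h_A|=O(U^{-1})$. Since $A$ has rank one, at those points $[v]$ or $[\eta]$ is within $O(U^{-1/2})$ of a fixed hyperplane. This completes the proof.
\end{proof}

Proposition~\ref{morse}, Lemma~\ref{mass} and \eqref{compare} prove Proposition~\ref{surf} for even $c\ge4$. For $c=2$ it holds because the mapping class group of the once-punctured Klein bottle is virtually $\ZZ$.

\subsection{An odd number of crosscaps}\label{sec:odd}
Let $J(S)$ be the complex of one-sided multicurves, and let $CJ(S)$ be the cone on it. A multicurve containing a two-sided curve has acyclic stabilizer. So Poincar\'e duality on the thick part of Teichm\"uller space gives
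\begin{equation}\label{dual}
\dim H_j^{\Mod(S)}(CJ(S),J(S))=b^{(2)}_{n-j}(\Mod(S)).
\end{equation}

\begin{proof}[End of the proof of Proposition~\ref{surf}]
We use induction on odd $c$. We may assume that $S$ is the complement of a one-sided curve in a surface $S'$ with $c+1$ crosscaps. The stabilizer of that curve is commensurable with $\Mod(S)$, and its link is $J(S)$. By the even case and \eqref{dual}, the equivariant homology of $J(S')$ is zero.

Include the orbit of the curve into $J(S')$, and then send each simplex to the sum of its classes in the stars of its vertices in that orbit, modulo their links. The composite is induced from $\mathrm{pt}\to(CJ(S),J(S))$. This map is therefore zero in homology, and \eqref{dual} gives
\[\dim H_j^{\Mod(S)}(J(S))=b_j^{(2)}(\Mod(S))+b_{n-1-j}^{(2)}(\Mod(S)).\]

The stabilizer of an $(i-1)$-simplex of $J(S)$ is commensurable with a mapping class group whose Teichm\"uller space has dimension $n-i$. By induction, or by the orientable case, it vanishes below $(n-i-1)/2$. The left side is thus zero for $j<(n-2)/2$. Since $n$ is odd, only the degree $(n-1)/2$ remains.
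\end{proof}

\section{The graph sum formula}

We now combine the preceding sections.

\begin{proof}[Proof of Theorem~\ref{A}]
Part (1) follows from Proposition~\ref{free}, since $\Out(F_r)$ has virtual cohomological dimension $2r-3$. Part (2) follows from Proposition~\ref{surf} and \cite[Appendix D]{Ki}.

Let $H$ be one-ended and not a closed surface group. By \cite[Theorem 5.1]{Le}, $\Out(H)$ is virtually an extension of the product of the mapping class groups of the surface vertices in the JSJ decomposition, with kernel $\ZZ^m$. Here $m$ is the number of edges minus the number of cyclic vertices, and every edge has exactly one cyclic endpoint. If $m>0$, then $\Out(H)$ is acyclic. If $m=0$, the graph is a star with cyclic leaves. Then either $\Out(H)$ is finite, or $H$ is obtained from a bordered surface by adjoining roots of its boundary curves and $\Out(H)$ is commensurable with a mapping class group. This proves (3).

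It remains to prove the formula, which is trivial for $(k,r)=(1,0)$. Choose subgroups $O_i\le\Out(G_i)$ of finite index as follows.

If $m>0$ for some $G_i$, choose $O_i$ with $\ZZ^m$ normal. The preimage of $\ZZ^m$ in $\Lambda_i(s)$ is normal and is an iterated mapping torus of $G_i^s$. So $\Lambda_i(s)$ is acyclic, and both sides of the formula vanish by Proposition~\ref{strata}.

Otherwise, take $O_i=1$ whenever $\Out(G_i)$ is finite. Each remaining $G_i$ is a closed surface group or is obtained from a bordered surface as above. It is residually finite \cite{Ws}, and $P(G_i)$ is a multiple of $t$, by the Mayer--Vietoris sequence in the bordered case. Choose $O_i$ isomorphic to a subgroup of finite index in a mapping class group. By Lemma~\ref{ext},
\[P(\Lambda_i(s))=P(O_i)P(G_i)^s,\]
and condition (b) of Proposition~\ref{strata} holds. The same identity is clear when $O_i=1$, and then condition (a) holds. Dividing by the index $N\prod[\Out(G_i):O_i]$, we obtain
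\[P(\Out(G))=\frac1N\prod_iP(\Out(G_i))\sum_\tau\frac{\prod_cP(D_{g_c,s_c})}{|\Aut(\tau)|}\prod_iP(G_i)^{s_i}.\]

By Proposition~\ref{free} and \eqref{degree}, the coefficient of $\prod P(G_i)^{s_i}$ in this sum is a nonnegative multiple of $t^{2k+2r-2-\sum s_i}$. It is therefore determined by its value at $t=-1$. That value is the orbifold Euler characteristic of the corresponding cubes, namely $\sum_{C,F}(-1)^{|F|}/|\Aut(C)|$, summed over graphs with valences $s_i$ and their admissible forests. This is the stated formula.
\end{proof}

\end{document}
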